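\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{claimproof}{\begin{proof}\renewcommand{\qedsymbol}{$\lrcorner$}}{\end{proof}}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\spn}{\mathrm{span}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\emwc}{\textsc{Edge Multiway Cut}}
\newcommand{\vmwc}{\textsc{Vertex Multiway Cut}}
\newcommand{\defparproblem}[4]{\par\vspace{3mm}\noindent\fbox{\begin{minipage}{0.96\textwidth}
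#1\hfill\textbf{Parameter:} #3\\[1mm]\textbf{Input:} #2\\[1mm]\textbf{Question:} #4
\end{minipage}}\vspace{3mm}\par}

\title{Deterministic polynomial kernels for Vertex Multiway Cut in minor-free graphs and Edge Multiway Cut in general graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that \vmwc{}, parameterized by the solution size $k$, has a deterministic polynomial kernel on graphs that exclude a fixed minor, and that \emwc{} has a deterministic kernel with $\Oh(k^6)$ edges on arbitrary graphs. Both problems were known to have polynomial kernels on planar graphs, while the best bound on general graphs was $k^{\Oh(\log k)}$. The two results come from one sparsification routine. It differs from earlier routines based on representative sets in that it labels vertices by subspaces of a constant-dimensional space, which lets a single determinant account for arbitrarily many components of a solution. We also obtain edge multicut-mimicking networks of polynomial size.
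\end{abstract}

\section{Introduction}

Kernelization measures how far an instance of a hard problem can be shrunk before one starts to solve it. A \emph{polynomial kernel} is a polynomial-time algorithm that replaces an instance with parameter $k$ by an equivalent instance whose size and parameter are polynomial in $k$.

For graph separation problems, the main source of polynomial kernels is the representative sets framework of Kratsch and Wahlstr\"om~\cite{KW}. It covers \textsc{Odd Cycle Transversal}, and gives a kernel with $\Oh(k^{s+1})$ vertices for \textsc{Multiway Cut} with $s$ terminals. These kernels are randomized, and the second is polynomial only for constant $s$. Jansen, Pilipczuk, and van Leeuwen~\cite{JPvL} removed both drawbacks for planar graphs: they gave deterministic polynomial kernels for \textsc{Odd Cycle Transversal} and for \vmwc{} with any number of terminals, the latter with $\Oh(k^{1486})$ vertices. They built on the sparsifier of Pilipczuk et al.~\cite{PPSvL}, which had already given a polynomial kernel for \emwc{} in planar graphs.

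The two halves of the theorem of~\cite{JPvL} have since developed differently. For \textsc{Odd Cycle Transversal}, Koana and Kumabe~\cite{KK} recently obtained a deterministic polynomial kernel on all graphs. For \textsc{Multiway Cut}, the known general bounds are quasi-polynomial. Wahlstr\"om~\cite{Wahlstrom} gave a randomized kernel of size $k^{\Oh(\log^3 k)}$ for the edge version, and Anand et al.~\cite{ALLS} improved it to $k^{\Oh(\log^2 k)}$. Very recently, Eiben, Sharma, and Wahlstr\"om~\cite{ESW} reached $k^{\Oh(\log k)}$ deterministically, for both the edge and the vertex version. In this paper we obtain polynomial bounds beyond planar graphs.

\begin{theorem}\label{thm:vertex}
For every fixed nonplanar graph $H$, \vmwc{} on $H$-minor-free graphs, parameterized by the solution size $k$, has a deterministic polynomial kernel. On planar graphs it has a deterministic kernel with $\Oh(k^{718})$ vertices.
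\end{theorem}

(For planar $H$ the treewidth is bounded, and the problem is solvable in polynomial time.) For edge deletions we need no assumption on the graph.

\begin{theorem}\label{thm:edge}
\emwc{} on general graphs, parameterized by the solution size $k$, has a deterministic kernel with $\Oh(k^6)$ vertices and edges.
\end{theorem}

In both problems we are given a graph $G$, a set $S$ of terminals, and an integer $k$, and we must pairwise separate the terminals by deleting at most $k$ non-terminal vertices or at most $k$ edges, respectively. The number of terminals is unrestricted. Theorem~\ref{thm:edge} settles the edge case of the question whether \textsc{Multiway Cut} has a polynomial kernel~\cite{KW,Wahlstrom,ESW}. We do not settle the vertex case on general graphs.

Our sparsifiers preserve optimal cuts for all partitions of the terminals at once. In the terminology of~\cite{Wahlstrom}, Theorem~\ref{thm:edgecover} gives a multicut-mimicking network with $\Oh(\kappa^6)$ edges, where $\kappa$ is the total degree of the terminals. The previous bound, even for existence, was $\kappa^{\Oh(\log\kappa)}$~\cite{Wahlstrom,ESW}. This also addresses the question about \textsc{Multicut} in the conclusions of~\cite{JPvL}, provided the number of requests is part of the parameter. In \textsc{Multicut}, only $p$ given pairs of terminals have to be separated.

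\begin{corollary}\label{cor:multicut}
With parameter $k+p$, there are deterministic polynomial kernels for \textsc{Edge Multicut} on general graphs and for \textsc{Vertex Multicut} (with undeletable terminals) on $H$-minor-free graphs, for every fixed nonplanar $H$.
\end{corollary}

\subparagraph{Techniques}
The proof in~\cite{JPvL} turns cuts into Steiner forests and depends on the embedding. We start instead from the strategy of~\cite{KW,Wahlstrom}. Call a vertex or an edge $e$ \emph{essential} if, for some partition of the terminals, it belongs to every minimum cut. It suffices to mark a small set containing all essential elements. To do so, one assigns a tensor to each element and separates the tensor of $e$ from almost all others by a multilinear form. In~\cite{KW} this form has one linear factor per block of the partition, which is why $s$ appears in the exponent. We construct a form of constant degree as follows.
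\begin{enumerate}
\item Take a minimum cut containing $e$, and give each component $C$ that it leaves a vector $z_C\in\Q^d$, where $d$ is a constant and the vectors are in general position.
\item Show that this assignment is optimal in a relaxed cut problem whose labels are subspaces of $\Q^d$. This is done by rounding subspace labelings to multiway cuts.
\item Deduce that there are $d$ linear maps with values in $\Q^d$ that are orthogonal to $z_C$ on each component $C$ and can be prescribed freely at $e$.
\item Take the determinant of these maps. It vanishes on all the components, but not at $e$.
\end{enumerate}
The last two steps are independent of the problem and are carried out in Section~\ref{sec:sparse}. In Section~\ref{sec:edge} we show that $d=5$ works for edge cuts. A deleted vertex, unlike an edge, may touch many components. In Section~\ref{sec:vertex} we use the excluded minor to divide the components into a constant number of groups, and show that $d=3$ works for each group.

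Several ingredients are borrowed. The tensor dimension count goes back to Lov\'asz~\cite{Lovasz}, and its use with a block of vectors per element is from~\cite{KK}. Our matrix and its analysis by a Wronskian adapt the construction of Kopparty and Saraf~\cite{KS}, as used for gammoids in~\cite{KK}. That construction simplifies the matching criterion of Chatterjee et al.~\cite{CGGRT}, which rests on the subspace designs of~\cite{GK}. We need a vector-valued version and prove it in full. Its hypothesis is a Hall condition on subspaces, of the kind familiar from noncommutative rank (see~\cite{HH}). Giving terminal classes vectors in general position is also the device behind the linear representation of Mader's path packing problem~\cite[Chapter~73]{Schrijver}. The rounding in Section~\ref{sec:edge} is min-wise hashing~\cite{Broder}, in the spirit of~\cite{KT}. The new parts are the determinant argument and the two optimality statements, Lemmas~\ref{lem:edgeshield} and~\ref{lem:vertexshield}.

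\section{Preliminaries}

Graphs are finite and undirected. We write $N(v)$ and $N[v]$ for the open and closed neighborhood of a vertex, and use the same notation for vertex sets. Let $\cT$ be a partition of $T\subseteq V(G)$. A set $X$ of vertices, or of edges, is a \emph{$\cT$-cut} if no component of $G\setminus X$ meets two blocks of $\cT$. A vertex $\cT$-cut may contain vertices of $T$. For $\Delta\subseteq V(G)$, the \emph{torso} of $G$ on $\Delta$ is the graph on $\Delta$ in which two vertices are adjacent if $G$ has a path between them with no internal vertex in $\Delta$.

All vector spaces are over $\Q$. Vectors $z_1,\ldots,z_m\in\Q^d$ are in \emph{general position} if any $d$ or fewer of them are linearly independent; for example, take $z_i=(1,i,\ldots,i^{d-1})$. For subspaces $Y,Y'$ we put $\dist(Y,Y')=\dim(Y+Y')-\dim(Y\cap Y')$.

The \emph{Wronskian} of rational functions $f_1,\ldots,f_s\in\Q(\xi)$ is the determinant of the matrix whose $j$-th column is $(f_j,f_j',\ldots,f_j^{(s-1)})$. It is nonzero when $f_1,\ldots,f_s$ are linearly independent over $\Q$ (see~\cite{BD}). Passing to another basis of their span multiplies it by a nonzero constant.

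\section{Sparsification}\label{sec:sparse}

\subsection{Overview}

Throughout this section, $\Gamma$ is a graph and $T\subseteq V(\Gamma)$. A \emph{labeling of dimension $d\ge1$} assigns a subspace $Y_v\subseteq\Q^d$ to each $v\in V(\Gamma)$. We define
\[
Y_v^\circ=\begin{cases}\bigcap_{u\in N[v]}Y_u&\text{if }v\notin T,\\ 0&\text{if }v\in T,\end{cases}
\qquad\qquad
\cost(Y)=\sum_{v\in V(\Gamma)}\bigl(\dim Y_v-\dim Y_v^\circ\bigr).
\]
The labeling $Y$ \emph{covers} $v$ if $Y_v^\circ\ne0$. For labelings of the same dimension, $Y\supseteq A$ means that $Y_v\supseteq A_v$ for all $v$.

\begin{definition}
A labeling $A$ \emph{shields} a vertex $e\notin T$ if every labeling $Y\supseteq A$ satisfies $\cost(Y)\ge\cost(A)$, with strict inequality whenever $Y$ covers $e$. The vertex $e$ is \emph{$D$-shielded} if there are labelings $A^1,\ldots,A^q$, with dimensions summing to $D$, such that each of them shields $e$, and all but at most $|T|$ vertices of $V(\Gamma)\setminus T$ are covered by at least one of them.
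\end{definition}

A labeling that shields $e$ does not cover $e$. In dimension one, a labeling is a vertex set, its cost is the size of its boundary, and it covers its interior. Shielding then corresponds to the closest cuts of~\cite{KW}. Our main sparsification tool allows any constant dimension.

\begin{theorem}\label{thm:mark}
For every fixed $D\ge1$ there is a deterministic polynomial-time algorithm that, given $\Gamma$ and $T$, marks at most $D^D(|T|+1)^{D+1}$ vertices, among them all $D$-shielded vertices.
\end{theorem}

The algorithm never computes a labeling. It works with one family of subspaces that serves all labelings at once.

\begin{lemma}\label{lem:rep}
Fix $D\ge1$. Given $\Gamma$ and $T$, one can compute in deterministic polynomial time an integer $\tau\ge1$, a space $\cV$ of dimension at most $D\tau(|T|+1)$, and subspaces $E_v\subseteq\cV$ for $v\notin T$, where $\tau$ is polynomial in $|V(\Gamma)|$ and the following holds. If a labeling $A$ of dimension $d\le D$ shields $e$, then $\dim E_e=\tau$, and for any linear functionals $\lambda_1,\ldots,\lambda_d$ on $E_e$ there is a $d$-linear form $\Phi$ on $\cV$ such that
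\begin{enumerate}
\item $\Phi(y_1,\ldots,y_d)=\lambda_1(y_1)\cdots\lambda_d(y_d)$ for all $y_1,\ldots,y_d\in E_e$;
\item $\Phi(y_1,\ldots,y_d)=0$ whenever $A$ covers $v$ and $y_1,\ldots,y_d\in E_v$.
\end{enumerate}
\end{lemma}

\subsection{From Lemma~\ref{lem:rep} to Theorem~\ref{thm:mark}}

\begin{proof}[Proof of Theorem~\ref{thm:mark}]
Apply Lemma~\ref{lem:rep} and run $|T|+1$ rounds. A round starts with the subspace $U=0$ of $\cV^{\otimes D}$ and scans the unmarked vertices $v\notin T$. If $\dim(U+E_v^{\otimes D})\ge\dim U+\tau^D$, it marks $v$ and replaces $U$ by $U+E_v^{\otimes D}$. This is Gaussian elimination over $\Q$ in polynomial dimension. Each round marks at most $(\dim\cV/\tau)^D\le D^D(|T|+1)^D$ vertices.

Let $e$ be $D$-shielded by $A^1,\ldots,A^q$, and suppose that $e$ is never marked. Different rounds mark disjoint sets, so in some round every marked vertex is covered by some $A^j$. Let $U$ be the current subspace when this round scans $e$, and let $\omega\in U\cap E_e^{\otimes D}$.

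Take any functionals $\lambda_1,\ldots,\lambda_D$ on $E_e$, and split them into consecutive groups whose sizes are the dimensions of $A^1,\ldots,A^q$. Lemma~\ref{lem:rep} gives a form $\Phi^j$ for $A^j$ and the $j$-th group. The functional $\Phi^1\otimes\cdots\otimes\Phi^q$ on $\cV^{\otimes D}$ vanishes on $E_v^{\otimes D}$ whenever some $A^j$ covers $v$, and hence on $U$. On $E_e^{\otimes D}$ it equals $\lambda_1\otimes\cdots\otimes\lambda_D$. So all such products vanish at $\omega$, which means $\omega=0$. As $\dim E_e^{\otimes D}=\tau^D$, the round marks $e$, a contradiction.
\end{proof}

\subsection{An explicit matrix}

Let $n=|V(\Gamma)|$, and set
\[
b=nD,\qquad \tau=2nb^2,\qquad t=D\tau,\qquad \ell=t+2b^2 .
\]
Choose distinct numbers $\alpha_v,\beta_v\in\{1,\ldots,2n\}$ for $v\in V(\Gamma)$. For $v\notin T$, let $F_v(r)$ be the span of the rational functions $(\xi-\alpha_v)^{-a}$ with $1\le a\le r$. Nonzero functions taken from these spaces for distinct vertices are linearly independent, since they have different poles.

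Let $\cW=\bigoplus_{w\in V(\Gamma)}\Q^\ell$. For $v\notin T$ and $f\in F_v(r)$, define $\varphi_v(f)\in\cW$ as follows. If $w\in N[v]$, its $w$-th block consists of the first $\ell$ Taylor coefficients of $f$ at $\beta_w$. All other blocks are zero. We use the same symbol for the induced map $F_v(r)\otimes\Q^d\to\cW\otimes\Q^d$. For a labeling $A$ of dimension $d$, put
\[
\cW_A=\bigoplus_{w\in V(\Gamma)}\Q^\ell\otimes A_w\ \subseteq\ \cW\otimes\Q^d .
\]
By the definition of $A_v^\circ$,
\begin{equation}\label{eq:inside}
\varphi_v(f)\otimes z\in\cW_A\qquad\text{for all } z\in A_v^\circ .
\end{equation}
The next lemma shows that, under a Hall-type condition, there are no further dependencies modulo $\cW_A$.

\begin{lemma}\label{lem:hall}
Let $A$ be a labeling of dimension $d\le D$, and let $t_v$, for $v\notin T$, be positive integers such that every labeling $Y\supseteq A$ satisfies
\begin{equation}\label{eq:hall}
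\sum_{v\notin T}t_v\,(\dim Y_v^\circ-\dim A_v^\circ)\ \le\ t\sum_{w\in V(\Gamma)}(\dim Y_w-\dim A_w).
\end{equation}
If $P_v\in F_v(t_v)\otimes\Q^d$ and $\sum_{v\notin T}\varphi_v(P_v)\in\cW_A$, then $P_v\in F_v(t_v)\otimes A_v^\circ$ for every $v\notin T$.
\end{lemma}
\begin{proof}
Fix a complement of each $A_v^\circ$ in $\Q^d$. By~\eqref{eq:inside} we may subtract from $P_v$ its component in $F_v(t_v)\otimes A_v^\circ$. We must then show that all $P_v$ are zero.

Write $P_v=\sum_a p_{v,a}(\xi-\alpha_v)^{-a}$ with $p_{v,a}\in\Q^d$, and let $Z_v$ be the span of the coefficients $p_{v,a}$. Thus $Z_v\cap A_v^\circ=0$. Put $s_v=\dim Z_v$ and $s=\sum_v s_v\le b$, and suppose that $s\ge1$. Define
\[
Y_w=A_w+\sum_{v\in N[w]\setminus T}Z_v,\qquad r_w=\dim Y_w-\dim A_w,\qquad r=\sum_w r_w .
\]
Then $Y_v^\circ\supseteq A_v^\circ\oplus Z_v$ for $v\notin T$, so~\eqref{eq:hall} gives $\sum_v t_vs_v\le tr$. In particular, $r\ge1$.

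Applying a linear functional $\zeta$ on $\Q^d$ to the coefficients of $P_v$ gives a scalar function $\zeta(P_v)\in F_v(t_v)$, which is zero exactly when $\zeta$ vanishes on $Z_v$. These functions therefore form a space $\cP_v$ of dimension $s_v$. The sum $\cP=\sum_v\cP_v$ is direct and has dimension $s$. Let $W\ne0$ be the Wronskian of a basis of $\cP$. We count its poles and zeros.

For the poles, use a basis composed of bases of the spaces $\cP_v$. Only $s_v$ columns have a pole at $\alpha_v$, and its order is at most $t_v+s$. There are no poles other than the $\alpha_v$. With multiplicities, $W$ thus has at most $\sum_v s_v(t_v+s)\le tr+s^2$ poles.

For the zeros, fix $w$. If $\zeta$ vanishes on $A_w$, then the assumption $\sum_v\varphi_v(P_v)\in\cW_A$ implies that
\[
g_\zeta=\sum_{v\in N[w]\setminus T}\zeta(P_v)\ \in\ \cP
\]
vanishes at $\beta_w$ to order at least $\ell$. As the sum of the $\cP_v$ is direct, $g_\zeta=0$ if and only if $\zeta$ vanishes on all of $Y_w$. So the functions $g_\zeta$ form a space of dimension $r_w$. Extend a basis of this space to a basis of $\cP$. In the resulting Wronskian, all entries are regular at $\beta_w$, and $r_w$ columns vanish there to order at least $\ell-s$. Summing over $w$, we see that $W$ has at least $r(\ell-s)$ zeros.

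Every entry of the Wronskian tends to zero at infinity, and so does $W$. Hence $W$ has fewer finite zeros than poles, which gives $r(\ell-t-s)<s^2$. This is impossible, because $r\ge1$ and $\ell-t-s\ge2b^2-b\ge s^2$.
\end{proof}

\subsection{Wrapping up with a determinant}

\begin{proof}[Proof of Lemma~\ref{lem:rep}]
Let $\cR=\sum_{v\notin T}\varphi_v(F_v(t))$ and $\cV=\cW/\cR$. Let $F_v'$ be the span of $(\xi-\alpha_v)^{-a}$ for $t<a\le t+\tau$, and let $E_v$ be the image of $\varphi_v(F_v')$ in $\cV$. The $j$-th Taylor coefficient of $(\xi-\alpha_v)^{-a}$ at $\beta_w$ is $\binom{-a}{j}(\beta_w-\alpha_v)^{-a-j}$. These numbers have polynomial bit length, so the construction takes polynomial time.

Condition~\eqref{eq:hall} holds for $d=1$, $A=0$, and $t_v=t$, since costs are nonnegative. Lemma~\ref{lem:hall} then gives $\dim\cR=(n-|T|)t$. Therefore
\[
\dim\cV=|T|t+n(\ell-t)=|T|t+\tau\le D\tau(|T|+1).
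\]

Now let $A$ be a labeling of dimension $d\le D$ that shields $e$, so that $A_e^\circ=0$. Take $t_e=t+\tau$, and $t_v=t$ for $v\ne e$. Condition~\eqref{eq:hall} becomes
\[
\tau\dim Y_e^\circ\le t\,(\cost(Y)-\cost(A)).
\]
It holds because $A$ shields $e$, costs are integers, and $\tau d\le t$. Suppose that $P\in F_e'\otimes\Q^d$ satisfies $\varphi_e(P)\in\cR\otimes\Q^d+\cW_A$. By Lemma~\ref{lem:hall}, $P$ equals an element of $F_e(t)\otimes\Q^d$, and so $P=0$. In other words, the map
\begin{equation}\label{eq:inj}
F_e'\otimes\Q^d\longrightarrow(\cW\otimes\Q^d)\big/(\cR\otimes\Q^d+\cW_A)
\end{equation}
induced by $\varphi_e$ is injective. In particular, $\dim E_e=\tau$.

Let $\lambda_1,\ldots,\lambda_d$ be given. Every functional on the domain of~\eqref{eq:inj} extends to its target. Hence for each $c\in\{1,\ldots,d\}$ there is a bilinear form $h_c$ on $\cV\times\Q^d$ that vanishes on the image of $\cW_A$ and satisfies $h_c(y,z)=\lambda_c(y)\,z(c)$ for $y\in E_e$. Here $z(c)$ is the $c$-th coordinate of $z$. With $u_1,\ldots,u_d$ the standard basis of $\Q^d$, define
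\[
\Phi(y_1,\ldots,y_d)=\det\bigl[h_c(y_c,u_j)\bigr]_{c,j=1}^d .
\]
This form is $d$-linear. If all $y_c$ lie in $E_e$, the matrix is diagonal with entries $\lambda_c(y_c)$. If all $y_c$ lie in $E_v$ and $A$ covers $v$, pick $0\ne z\in A_v^\circ$. By~\eqref{eq:inside}, $h_c(y_c,z)=0$ for every $c$. So $z$ is in the kernel of the matrix, and the determinant is zero.
\end{proof}

\section{Edge Multiway Cut}\label{sec:edge}

In this section graphs may have parallel edges, and cuts are edge sets.

\defparproblem{\emwc}{A graph $G$, a set $S\subseteq V(G)$ of terminals, and an integer $k$.}{$k$}{Can one delete at most $k$ edges so that no two terminals remain connected?}

The kernel is a consequence of the following statement.

\begin{theorem}\label{thm:edgecover}
Given a graph $G$ and a set $S\subseteq V(G)$ of total degree $\kappa$, one can compute in deterministic polynomial time a set of $\Oh(\kappa^6)$ edges that contains all edges incident with $S$, and contains a minimum $\cS$-cut for every partition $\cS$ of $S$.
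\end{theorem}

\subsection{Rounding subspaces to cuts}

Let $z_1,\ldots,z_m\in\Q^5$ be in general position. For a subspace $Y\subseteq\Q^5$, let $I(Y)=\{i: z_i\in Y\}$.

\begin{lemma}\label{lem:round}
There is a random map $\rho$, with finitely many outcomes, from the subspaces $Y$ with $I(Y)\ne\emptyset$ to $\{1,\ldots,m,*\}$, such that:
\begin{enumerate}
\item $\rho(\spn(z_i))=i$ always;
\item $\Pr[\rho(Y)\ne\rho(Y')]\le\frac12\dist(Y,Y')$;
\item if $Y\cap Y'\ne0$, then with positive probability $\rho(Y)=\rho(Y')$ or $*\in\{\rho(Y),\rho(Y')\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\dim Y=s\le4$, then $1\le|I(Y)|\le s\le2^{s-1}$ by general position. Take new symbols $*_1,\ldots,*_7$, and define
\[
j(Y)=2^{s-1}-|I(Y)|,\qquad M(Y)=I(Y)\cup\{*_1,\ldots,*_{j(Y)}\},
\]
so that $|M(Y)|=2^{s-1}$. Order $\{1,\ldots,m,*_1,\ldots,*_7\}$ uniformly at random. Let $\rho(Y)$ be the first element of $M(Y)$, where every $*_j$ is read as $*$. Finally, let $\rho(\Q^5)=*$. The first property is clear.

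The second property is trivial unless $\dist(Y,Y')=1$. So let $Y\subset Y'$ have dimensions $s$ and $s+1$. If $s\le3$, then
\[
j(Y)\le2^{s-1}-1\le2^s-(s+1)\le j(Y').
\]
Thus $M(Y)$ is a subset of $M(Y')$ of half its size. With probability $\frac12$ it contains the first element of $M(Y')$, and then $\rho(Y)=\rho(Y')$. If $s=4$, then $\rho(Y')=*$, and $\Pr[\rho(Y)\ne*]=|I(Y)|/8\le\frac12$.

For the third property, assume that neither $\rho(Y)$ nor $\rho(Y')$ can be $*$. Then both are proper subspaces with $j(Y)=j(Y')=0$, so each is spanned by at most two of the $z_i$. Any four of the $z_i$ are independent, so $Y\cap Y'\neq0$ implies that $I(Y)$ and $I(Y')$ share an index. With positive probability this index comes first in the order.
\end{proof}

Assume now that $G$ has no loops and that all terminals have degree one. Let $\Gamma$ be the line graph of $G$, and let $T\subseteq V(\Gamma)$ be the set of edges incident with $S$.

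\begin{lemma}\label{lem:edgeshield}
If an edge $e\notin T$ belongs to every minimum $\cS$-cut for some partition $\cS$ of $S$, then $e$ is $5$-shielded in $(\Gamma,T)$.
\end{lemma}
\begin{proof}
Let $X$ be a minimum $\cS$-cut. Since $T$ is an $\cS$-cut, $|X|\le|T|$. Number the components of $G\setminus X$ from $1$ to $m$, and let $i(u)$ be the number of the component containing $u$. For an edge $f=uv$, define
\[
A_f=\spn(z_{i(u)},z_{i(v)})\subseteq\Q^5 .
\]
If $f\notin X\cup T$, then $A_f^\circ=A_f$ is a line. So $A$ covers all edges outside $X\cup T$, and $\cost(A)\le2|X|+|T\setminus X|$. It remains to show that $A$ shields $e$.

Let $Y\supseteq A$. We transfer the labels to the vertices of $G$, ignoring isolated ones. Put $Y_u=\spn(z_{i(u)})$ for $u\in S$, and $Y_u=\bigcap_{f\ni u}Y_f$ for $u\notin S$. In both cases $z_{i(u)}\in Y_u$. Every edge $f=uv$ satisfies $Y_f\supseteq Y_u+Y_v$. If $f\notin T$, then $Y_f^\circ=Y_u\cap Y_v$, so $f$ contributes at least $\dist(Y_u,Y_v)$ to the cost. If $f\in T$, it contributes $\dim Y_f\ge\dist(Y_u,Y_v)+\dim(Y_u\cap Y_v)$, and the last term is positive when $f\notin X$. Hence
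\begin{equation}\label{eq:edgecost}
\cost(Y)\ge|T\setminus X|+\sum_{uv\in E(G)}\dist(Y_u,Y_v).
\end{equation}

Color each vertex $u$ by $\rho(Y_u)$, with $\rho$ from Lemma~\ref{lem:round}, and let $X_\rho$ be the set of edges whose ends have different colors. Each terminal $u$ gets color $i(u)$. Two terminals connected in $G\setminus X_\rho$ are therefore connected in $G\setminus X$, so $X_\rho$ is an $\cS$-cut and $|X_\rho|\ge|X|$. By~\eqref{eq:edgecost} and Lemma~\ref{lem:round},
\begin{equation}\label{eq:edgefinal}
\cost(Y)\ge|T\setminus X|+2\,\mathbb{E}|X_\rho|\ge|T\setminus X|+2|X|\ge\cost(A).
\end{equation}

Suppose that $Y$ covers $e=uv$, that is, $Y_u\cap Y_v\ne0$. With positive probability, $u$ and $v$ have the same color or one of them has color $*$. In the second case, give all vertices of color $*$ the color of the other end of $e$. This changes the color of no terminal and creates no new bichromatic edge. In both cases $X_\rho$ contains an $\cS$-cut that avoids $e$. Such a cut is not minimum, so $|X_\rho|>|X|$. Thus the middle inequality in~\eqref{eq:edgefinal} is strict.
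\end{proof}

\subsection{Obtaining a kernel}

\begin{proof}[Proof of Theorem~\ref{thm:edgecover}]
Discard loops, and split each terminal into copies of degree one. If the copies of each terminal are kept in one block, the cuts for a partition do not change. So we may assume that the terminals have degree one, and $|T|\le\kappa$.

Apply Theorem~\ref{thm:mark} to $(\Gamma,T)$ with $D=5$. Suppose that an edge $e\notin T$ is unmarked. By Lemma~\ref{lem:edgeshield}, every partition has a minimum cut avoiding $e$. The cuts of $G/e$ are exactly the cuts of $G$ that avoid $e$, so every minimum cut of $G/e$ is a minimum cut of $G$. Contract $e$, discard loops, and repeat. When all edges outside $T$ are marked, at most $\kappa+5^5(\kappa+1)^6$ edges remain, and we return them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:edge}]
We bound the total degree of the terminals using the isolating cuts of Dahlhaus et al.~\cite{DJPSY}. Let $\delta(U)$ be the number of edges leaving $U\subseteq V(G)$. For a terminal $s$, compute a set $U$ with $U\cap S=\{s\}$ that minimizes $\delta(U)$. View an optimal solution as a partition $(V_{s'})_{s'\in S}$ of $V(G)$ with $s'\in V_{s'}$. By submodularity,
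\[
\delta(V_s\cup U)\le\delta(V_s)+\delta(U)-\delta(V_s\cap U)\le\delta(V_s).
\]
So moving $U$ into $V_s$ does not increase the cost, and we may identify all of $U$ with $s$. Do this for each terminal in turn. Afterwards $\deg(s)\le\delta(V_s)$ for every terminal $s$ and every such partition, so the total degree of $S$ is at most twice the optimum. If it exceeds $2k$, answer \textsc{no}.

Otherwise apply Theorem~\ref{thm:edgecover}, contract all edges outside the returned set, and discard loops and isolated vertices. The optimum is unchanged, and $\Oh(k^6)$ edges remain. Subdividing every edge once makes the graph simple.
\end{proof}

\section{Vertex Multiway Cut}\label{sec:vertex}

In this section graphs are simple, and cuts are vertex sets.

\defparproblem{\vmwc}{A graph $G$, a set $S\subseteq V(G)$ of terminals, and an integer $k$.}{$k$}{Can one delete at most $k$ vertices of $V(G)\setminus S$ so that no two terminals remain connected?}

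Bypassing a vertex may create large clique minors. We therefore leave the graph intact and shrink a set $\Delta$ of deletable vertices.

\begin{theorem}\label{thm:vertexcover}
For every $h$ there are a constant $\gamma$ and a deterministic polynomial-time algorithm for the following task. Given a $K_h$-minor-free graph $G$ and sets $T\subseteq\Delta\subseteq V(G)$, compute a set $\Delta'$ of size $\Oh(|T|^\gamma)$ with $T\subseteq\Delta'\subseteq\Delta$ such that, for every partition $\cT$ of $T$, some smallest $\cT$-cut contained in $\Delta$ is contained in $\Delta'$. For planar $G$ one can take $\gamma=716$.
\end{theorem}

\subsection{Shielding with a group of components}

In this subsection, $\Gamma$ is any graph, $\cT$ is a partition of $T\subseteq V(\Gamma)$, and $e\notin T$ is a vertex that belongs to every minimum $\cT$-cut. Fix a minimum $\cT$-cut $X$. Let $\cC$ be the set of components of $\Gamma\setminus X$ that meet $T$. The remaining components are handled in dimension one.

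\begin{lemma}\label{lem:empty}
Some labeling of dimension one shields $e$ and covers all vertices in components of $\Gamma\setminus X$ that do not meet $T$.
\end{lemma}
\begin{proof}
Let $A_v=\Q$ on $X$ and on these components, and $A_v=0$ elsewhere. Then $A$ covers the required vertices, and $\cost(A)\le|X|$. For $Y\supseteq A$, let $X'=\{v: Y_v\ne Y_v^\circ\}$, so that $\cost(Y)=|X'|$. Vertices of $T\setminus X'$ have label $0$, and adjacent vertices outside $X'$ have equal labels. Hence a component of $\Gamma\setminus X'$ that meets $T$ avoids $X$. So $X'$ is a $\cT$-cut, and $|X'|\ge|X|$. If $Y$ covers $e$, then $e\notin X'$, and the inequality is strict.
\end{proof}

\begin{definition}
Let $I\subseteq\cC$. A vertex of $X$ is \emph{$I$-shared} if it is adjacent to at least two members of $I$. The set $I$ is \emph{good} if each $I$-shared vertex can be assigned four members of $I$ adjacent to it, so that no member is assigned twice.
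\end{definition}

\begin{lemma}\label{lem:vertexshield}
If $I\subseteq\cC$ is good, then some labeling of dimension three shields $e$ and covers $C\setminus T$ for every $C\in I$.
\end{lemma}
\begin{proof}
Choose vectors $z_C\in\Q^3$, for $C\in I$, in general position, and let
\[
A_v=\spn\{z_C: C\in I,\ v\in N[C]\}.
\]
This labeling covers the required vertices. Let $T_I$ be the set of vertices of $T$ that lie in members of $I$. Let $X_1$ consist of the vertices of $X$ adjacent to exactly one member of $I$, and $X_2$ of the $I$-shared ones. Then $\cost(A)\le|T_I|+|X_1|+3|X_2|$. As $I$ is good, $A_x=\Q^3$ for $x\in X_2$.

Let $Y\supseteq A$. Put $L_v=\spn(z_C)$ if $v\in T\cap C$ for some $C\in I$, and $L_v=Y_v^\circ$ otherwise. Then $L_v\subseteq Y_u$ for all $u\in N[v]$, and $z_C\in L_v$ for all $v\in C\in I$. With $c_v=\dim Y_v-\dim L_v$ we have $\cost(Y)=|T_I|+\sum_vc_v$. It thus suffices to prove
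\begin{equation}\label{eq:goal}
\sum_v c_v\ge|X_1|+3|X_2|,
\end{equation}
with strict inequality if $Y$ covers $e$.

Fix a linear order on $I$. We define three colorings $\rho_1,\rho_2,\rho_3$ of the subspaces of $\Q^3$, with colors in $I\cup\{0,*\}$. In all three, the zero space has color $0$, and $\spn(z_C)$ has color $C$. A plane contains at most two of the vectors $z_C$. If it contains at least one, then $\rho_2$ colors it by the first such $C$, and $\rho_3$ by the last. All values not yet specified are $*$.

Call a vertex $v$ \emph{$j$-uniform} if $\rho_j$ is constant on the subspaces between $L_v$ and $Y_v$, inclusive. This constant is then the color of $v$.

\begin{claim}\label{cl:nonuniform}
For each $j$, at least $|X_1|+|X_2|$ vertices are not $j$-uniform. If $Y$ covers $e$, the inequality is strict for $j=1$.
\end{claim}
\begin{claimproof}
Let $X'$ consist of the vertices that are not $j$-uniform and the vertices $x\in X$ with $Y_x=0$. There are at most $|X|-|X_1|-|X_2|$ vertices of the second kind. For the first statement it is therefore enough to show that $X'$ is a $\cT$-cut.

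For an edge $uv$, the space $Y_u\cap Y_v$ lies between $L_u$ and $Y_u$, and also between $L_v$ and $Y_v$. So every component of $\Gamma\setminus X'$ has a single color. A vertex of $T\setminus X'$ has color $C$ if it lies in $C\in I$, and color $0$ otherwise. Hence a component of color $*$ avoids $T$, and a component of color $C$ meets $T$ only inside $C$. A component of color $0$ avoids $X$. In each case the component meets at most one block of $\cT$.

Now let $j=1$ and $Y_e^\circ\ne0$. A neighbor $u\notin X'$ of $e$ has color $\rho_1(Y_u\cap Y_e)$, and $Y_u\cap Y_e\supseteq Y_e^\circ$. Since $\rho_1$ gives color $*$ to all spaces of dimension at least two, the color of $u$ is $*$ or $\rho_1(Y_e^\circ)\neq 0$. As $e\notin T$, the set $X'\setminus\{e\}$ is still a $\cT$-cut. It avoids $e$, so $|X'|>|X|$.
\end{claimproof}

Let $n_v$ be the number of indices $j$ for which $v$ is not $j$-uniform, and call $\sigma_v=3c_v-n_v$ the \emph{slack} of $v$. We have $n_v\le3$, and $n_v=0$ if $c_v=0$. So $\sigma_v\ge\max(0,3c_v-3)$.

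\begin{claim}\label{cl:slack}
If $x\in X$ is adjacent to $C\in I$, then $\sum_{v\in C}\sigma_v\ge\dim(L_x+\spn(z_C))-1$.
\end{claim}
\begin{claimproof}
Let $g=\dim(L_x+\spn(z_C))$. Take a path $v_1,\ldots,v_r$ in $C$ from a neighbor of $x$ to a vertex of $T$. Then $\dim Y_{v_1}\ge g$, $\dim L_{v_r}=1$, and $L_{v_i}\subseteq Y_{v_{i+1}}$ for $i<r$. For each integer $a$ with $2\le a\le g$, the first vertex $v$ on the path with $\dim L_v<a$ has $\dim Y_v\ge a$. We charge $a$ to this vertex.

Consider the pair $(\dim L_v,\dim Y_v)$ of a charged vertex. If it is $(1,2)$, then $L_v=\spn(z_C)$, and $\rho_2$ or $\rho_3$ gives $Y_v$ color $C$. If it is $(2,3)$, then $v$ is $1$-uniform. In these two cases $v$ is charged once, and $\sigma_v\ge1$. If it is $(1,3)$, then $v$ is charged at most twice, and $\sigma_v\ge3$.
\end{claimproof}

Let $x\in X_2$, so that $c_x=3-\dim L_x$. We add up the slack of $x$ and of its four assigned components, using Claim~\ref{cl:slack} and general position.
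\begin{itemize}
\item If $\dim L_x=0$, then $\sigma_x\ge6$.
\item If $\dim L_x=1$, then $\sigma_x\ge3$, and at least three of the components have slack at least $1$.
\item If $\dim L_x\ge2$, then all four components have slack at least $1$, and at least two have slack at least $2$.
\end{itemize}
The total is always at least $6$. No component is assigned twice, so $\sum_v\sigma_v\ge6|X_2|$. Together with Claim~\ref{cl:nonuniform}, this gives
\[
3\sum_vc_v=\sum_vn_v+\sum_v\sigma_v\ge3(|X_1|+|X_2|)+6|X_2|,
\]
strictly if $Y$ covers $e$. This is~\eqref{eq:goal}.
\end{proof}

\subsection{Dividing the components into groups}

Let $B$ be the bipartite graph on $X\cup\cC$ in which each $x\in X$ is joined to the components adjacent to it. The excluded minor is used only through $B$.

\begin{lemma}\label{lem:groups}
For every $h$ there is a constant $q$ such that, if $B$ is $K_h$-minor-free, then $\cC$ can be partitioned into $q$ good sets, some possibly empty. If $B$ is planar, $q=238$ suffices.
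\end{lemma}
\begin{proof}
Say that $I\subseteq\cC$ has \emph{width} at most $a$ if each member of $I$ is adjacent to at most $a$ vertices that are $I$-shared. We first obtain bounded width, by one step of transitive fraternal augmentation~\cite{NOdM}.

\begin{claim}\label{cl:width}
The set $\cC$ can be partitioned into a bounded number of sets of bounded width, with bounds depending only on $h$. If $B$ is planar, $14$ sets of width at most $2$ suffice.
\end{claim}
\begin{claimproof}
There is an integer $c\ge2$, depending only on $h$, such that every simple minor of $B$ on $n$ vertices has at most $cn$ edges~\cite{Mader}. By Hall's theorem, $B$ has an orientation with out-degrees at most $a=c$. If $B$ is planar, we can take $c=3$ and, as $B$ is bipartite, $a=2$.

Two members of $\cC$ \emph{conflict} if they have a common neighbor $x$ with an arc from $x$ to at least one of them. Consider any $n\ge1$ members of $\cC$. At most $a^2n$ conflicts among them have the form $C\to x\to C'$. The others have the form $C\leftarrow x\to C'$, and each $x$ gives at most $\binom a2$ of these. Choosing at most one such pair for each $x$ yields a minor of $B$. So there are at most $\binom a2cn$ conflicts of the second form.

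The conflict graph thus has bounded degeneracy, and hence a proper coloring with a bounded number of colors. In the planar case there are fewer than $4n+3n$ conflicts, so the graph is $13$-degenerate and $14$-colorable. If $I$ is a color class and $x$ is $I$-shared, all edges between $I$ and $x$ are directed towards $x$. So $I$ has width at most $a$.
\end{claimproof}

\begin{claim}\label{cl:good}
Let $q_2=17$, and $q_a=1+4(2a-1)q_{a-1}$ for $a\ge3$. For $a\ge2$, every set $I$ of width at most $a$ can be partitioned into $q_a$ good sets.
\end{claim}
\begin{claimproof}
Let $X_I$ be the set of $I$-shared vertices. For $U\subseteq X_I$, let $N_I(U)$ be the set of members of $I$ adjacent to $U$. Choose $U\subseteq X_I$ maximizing $4|U|-|N_I(U)|$. Every $U'\subseteq X_I\setminus U$ then has at least $4|U'|$ neighbors in $I_0=I\setminus N_I(U)$. All $I_0$-shared vertices lie in $X_I\setminus U$, so $I_0$ is good by Hall's theorem.

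Every set $J\subseteq N_I(U)$ has at least $|J|/4$ neighbors in $U$, as otherwise removing these neighbors from $U$ would increase the objective. By Hall's theorem, each $C\in N_I(U)$ can choose a neighbor $x_C\in U$ so that no vertex is chosen more than four times. Split $N_I(U)$ into four sets on each of which $C\mapsto x_C$ is injective. Let $J$ be one of them.

Suppose that $a\ge3$. For distinct $C,C'\in J$, draw an arc from $C$ to $C'$ if $C$ is adjacent to $x_{C'}$. The out-degrees are at most $a-1$, so this digraph has a proper coloring with $2a-1$ colors. Within the color class of $C$, the vertex $x_C$ is adjacent only to $C$. Each class therefore has width at most $a-1$, and induction applies.

Suppose that $a=2$. We split $J$ into four good sets, which gives $1+4\cdot4=17$ sets in total. Each $C\in J$ has at most one neighbor $p_C\in X_I\setminus\{x_C\}$. Call $C$ the \emph{parent} of $x_C$ and, if $p_C$ exists, a \emph{child} of $p_C$. In the latter case, view $C$ as an arc from $x_C$ to $p_C$. The resulting digraph on $X_I$ has out-degrees at most one. Each of its components is a tree directed towards a root, or a directed cycle with trees directed towards it.

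We color $J$ with four colors. First color the arcs of each cycle so that consecutive arcs differ, and color the parent of each root, if it has one. Then process the vertices $x\in X_I$ by increasing distance from the root or cycle. When $x$ is processed, its parent, if any, is colored. At most one of its children is colored, and differently from the parent. If $x$ has at most three children, extend the coloring so that its parent and children all have distinct colors. Otherwise extend it so that all its children have one color, different from that of the parent.

If $x$ is shared by a color class, then this class contains at least four children of $x$, and we assign four of them to $x$. Different vertices have different children, so every class is good.
\end{claimproof}

The two claims prove the lemma, with $q=14\cdot17=238$ in the planar case.
\end{proof}

\subsection{Obtaining a kernel}

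\begin{proof}[Proof of Theorem~\ref{thm:vertexcover}]
Let $\Gamma$ be the torso of $G$ on $\Delta$. The $\cT$-cuts of $\Gamma$ are exactly the $\cT$-cuts of $G$ contained in $\Delta$. Take $q$ from Lemma~\ref{lem:groups}, and let $D=3q+1$.

Suppose that $e\in\Delta\setminus T$ belongs to every minimum $\cT$-cut of $\Gamma$, and let $X$ be such a cut. Then $|X|\le|T|$. Distinct components of $\Gamma\setminus X$ lie in distinct components of $G\setminus X$. If $x\in X$ is adjacent in $\Gamma$ to one of the former, it is adjacent in $G$ to the corresponding one of the latter. Hence the graph $B$ is a minor of $G$, and Lemma~\ref{lem:groups} applies. Lemmas~\ref{lem:empty} and~\ref{lem:vertexshield} now give labelings of total dimension $D$ that shield $e$ and together cover $\Delta\setminus(T\cup X)$. So $e$ is $D$-shielded.

Apply Theorem~\ref{thm:mark} to $(\Gamma,T)$. If some $v\in\Delta\setminus T$ is unmarked, then every partition has a minimum cut in $\Gamma$ that avoids $v$. Remove $v$ from $\Delta$ and repeat. At the end, $|\Delta|=\Oh(|T|^{3q+2})$. For planar graphs, $3q+2=716$.
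\end{proof}

As in~\cite{JPvL}, we bound the neighborhood of the terminals by linear programming. The standard relaxation puts nonnegative weights of minimum total on the non-terminals, so that every path between two terminals has weight at least one. We use two known facts (see also~\cite{CPPW}). A half-integral optimum can be found in polynomial time~\cite{GVY}. Given an optimum, some minimum multiway cut avoids all vertices that can be reached from a terminal by a path of weight zero~\cite{Guillemot}.

\begin{proof}[Proof of Theorem~\ref{thm:vertex}]
Let $(G,S,k)$ be an instance. Answer \textsc{no} if two terminals are adjacent or the value of the relaxation exceeds $k$. Otherwise take a half-integral optimum, and contract into each terminal the vertices it reaches by paths of weight zero. This gives an equivalent instance. Every neighbor of a terminal now has weight at least $\frac12$, so there are at most $2k$ of them. A vertex adjacent to two terminals is in every solution, so we delete it and decrease the budget, answering \textsc{no} if the budget becomes negative. Finally, delete isolated terminals.

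Call the result $(G',S',k')$. The graph $G'$ is a minor of $G$, and the sets $N(s)$, for $s\in S'$, form a partition $\cT$ of a set $T$ with $|S'|\le|T|\le2k$. We may assume that $T\neq\emptyset$. The multiway cuts of $(G',S')$ are exactly the $\cT$-cuts of $G'\setminus S'$. Apply Theorem~\ref{thm:vertexcover} to $G'\setminus S'$ with $\Delta=V(G')\setminus S'$. We obtain a set $\Delta'\supseteq T$ of size $\Oh(k^\gamma)$ that contains a minimum multiway cut.

The torso of $G'$ on $\Delta'\cup S'$ gives an equivalent instance of polynomial size, although it may contain $H$ as a minor. The problem is in NP. It is NP-hard on planar graphs, as one sees by attaching a pendant terminal to every vertex of a planar \textsc{Vertex Cover} instance~\cite{GJS}. So a polynomial-time reduction maps the torso instance to an equivalent planar instance of size polynomial in $k$. This instance is $H$-minor-free, and it is the kernel.

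For the explicit bound on planar graphs, we finish with the construction from~\cite[Section~5.2]{JPvL} instead. Contract each component of $G'\setminus(\Delta'\cup S')$ to a vertex. As long as the neighborhood of one such vertex is contained in that of another, delete the former. Neither operation changes which subsets of $\Delta'$ are multiway cuts. In a planar bipartite graph, a side whose vertices have pairwise incomparable neighborhoods is at most five times as large as the other side, if the latter is nonempty~\cite[Lemma~2.2]{JPvL}. So $\Oh(|\Delta'|)$ contracted vertices remain, and by planarity their total degree is $\Oh(|\Delta'|)$.

Replace each remaining contracted vertex, say of degree $r$, by a grid with $k'+1$ rows and $(k'+1)r$ columns. Join its neighbors, in their cyclic order, to consecutive groups of $k'+1$ vertices of the bottom row. The graph stays planar, and any two of these neighbors are linked through the grid by $k'+1$ internally disjoint paths. Hence a solution of the new instance, restricted to $\Delta'$, is a solution of the old one. Conversely, an old solution inside $\Delta'$ remains a solution. The new graph has $\Oh(k^2|\Delta'|)=\Oh(k^{718})$ vertices.
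\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:multicut}]
Let $S$ be the set of the at most $2p$ vertices that occur in requests.

For edge deletions, join each $s\in S$ to a new vertex by $k+1$ parallel edges, and move the requests to the new vertices. The instance is equivalent, and its terminals have total degree at most $2p(k+1)$. A solution partitions the terminals according to the components it leaves, and any minimum cut for this partition is again a solution. So we may contract all edges outside the set given by Theorem~\ref{thm:edgecover}. This leaves $\Oh((pk)^6)$ edges.

For vertex deletions, attach $k+1$ pendant vertices to each $s\in S$, and let $T$ be the set of these new vertices. The graph is still $K_h$-minor-free for $h=|V(H)|$. Apply Theorem~\ref{thm:vertexcover}, with $\Delta$ consisting of all vertices outside $S$. A solution of the original instance partitions $T$ according to the components it leaves, so $\Delta'$ contains a cut $X'$ of size at most $k$ for this partition. Each $s\in S$ keeps a pendant vertex outside $X'$. Hence $X'\setminus T$ is a solution of the original instance. The torso of the original graph on $(\Delta'\setminus T)\cup S$ thus gives an equivalent instance of polynomial size. We map it to a planar instance by NP-hardness, as above.
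\end{proof}

\section{Conclusions}

Several questions remain. First, does \vmwc{} have a polynomial kernel on general graphs? Theorem~\ref{thm:mark} and Lemma~\ref{lem:vertexshield} hold for all graphs, but Lemma~\ref{lem:groups} fails when the deleted vertices and the components are densely connected. Second, our exponent for $H$-minor-free graphs depends on $H$, and it is large already in the planar case. Almost all of it comes from the number of groups, so a rounding that handles more components at once would reduce it directly. Third, we do not know whether the exponent $6$ for \emwc{} is optimal. Finally, our results say nothing about \textsc{Multicut} on planar graphs parameterized by $k$ alone, or about the \textsc{Vertex Planarization} problem that motivated~\cite{JPvL}.

\end{document}
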